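\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ran}{\on{Ran}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Mat}{\on{Mat}}
\newcommand{\Sect}[1]{\mathbf{Sect}(#1)^{\on{rat}}}
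\newcommand{\Maps}[1]{\mathbf{Maps}(X,#1)^{\on{rat}}}

\begin{document}

\title{Contractibility of the space of rational sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth rationally connected variety over the function field of a curve in characteristic $0$. We show that the space of rational sections of $Y$ is homologically contractible, and that over $\BC$ its homotopy type is trivial. For constant $Y$ this contains Gaitsgory's conjecture on spaces of rational maps, and in that case we also prove a converse.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\ssec{The problem and the result}

\sssec{}
Fix an algebraically closed field $k$ of characteristic $0$ and a smooth connected projective curve $X$ over $k$, with function field $K$.

Gaitsgory attached to an affine $k$-variety $Y$ a prestack $\Maps{Y}_{\Ran X}$ of rational maps from $X$ to $Y$. He proved that it has the homology of a point if $Y$ is connected and is covered by open subsets of $\BA^n$ \cite[Theorem 1.8.2]{Ga}. When $Y$ is a group $G$, this gives a uniformization of $\Bun_G$ with contractible fibers. He conjectured that it is enough for $Y$ to be smooth and rational, and that over $\BC$ the homotopy type itself is then trivial \cite[Conjecture 1.8.6 and Sect.~0.5]{Ga}.

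\sssec{}
A rational map is a $K$-point, so the question makes sense for every variety $Y$ over $K$. The set $Y(K)$ is the set of $k$-points of a prestack $\Sect{Y}$, the space of \emph{rational sections}; see Sect.~\ref{sss:sect}. If $Y$ is a $k$-variety, we write $\Maps{Y}$ for $\Sect{Y_K}$.

We call a smooth variety \emph{rationally connected} if it is geometrically integral and birational to a smooth projective variety that is geometrically rationally connected. The theorem of Graber, Harris and Starr \cite{GHS} says that a smooth projective rationally connected variety over $K$ has a $K$-point. Our main result says that this point is unique up to a contractible space of choices.

\begin{thm}\label{t:main}
Let $Y$ be a smooth rationally connected variety over $K$.

\noindent{\rm(a)} The prestack $\Sect{Y}$ is homologically contractible.

\noindent{\rm(b)} If $k=\BC$, its homotopy type is trivial.
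\end{thm}

The variety $Y$ need not be proper or affine, and nothing is assumed about its reduction at the points of $X$. In particular, we obtain Gaitsgory's conjecture for a larger class of targets:

\begin{cor}\label{c:main}
Let $Y$ be a smooth rationally connected variety over $k$. Then $\Maps{Y}$ is homologically contractible, and has trivial homotopy type if $k=\BC$. If $Y$ is affine, the same holds for $\Maps{Y}_{\Ran X}$.
\end{cor}

\sssec{}
Among hypotheses on a smooth target that pass to open subsets, this one is the weakest possible, whatever the curve $X$:

\begin{thm}\label{t:converse}
Let $k=\BC$, and let $Y$ be a smooth connected $\BC$-variety that is not rationally connected.

\noindent{\rm(a)} For some non-empty affine open $U\subset Y$, the prestack $\Maps{U}$ is not homologically contractible.

\noindent{\rm(b)} If $Y$ is projective, then $H_{2r}(\Maps{Y})\neq0$, where $r>0$ is the dimension of the maximal rationally connected quotient of $Y$.
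\end{thm}

\begin{rem}
Part (b) has no analog for non-constant $Y$, since an elliptic curve over $K$ may have a single $K$-point. We do not treat positive characteristic: the proof of Theorem~\ref{t:main} uses the classical topology.
\end{rem}

\ssec{Relation to earlier work}

\sssec{}
Barlev \cite{Ba} compared the models of the space of rational maps, all of which go back to Drinfeld, and extended the contractibility theorem to further moduli problems. Gaitsgory and Lurie \cite{GL} proved an $\ell$-adic version for semi-simple simply connected groups over $K$.

Banecki \cite{Ban} showed that a smooth retract rational variety is, Zariski locally, a retract of an open subset of an affine space. Combined with \cite{Ga} and \cite{Ba}, this already gives homological contractibility for constant retract rational targets, and so the homological form of Gaitsgory's conjecture. Such a reduction to affine space is not available for a general rationally connected variety, for instance for the threefold of Artin and Mumford \cite{AM}.

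\sssec{}
On the side of rationally connected varieties, statements about deforming one curve into another, after adding rational curves, are due to Tian--Zong \cite{TZ} and Koll\'ar--Tian \cite{KT}. More recently, Du--Guo--Xie \cite{DGX} and Hu--Wu \cite{HW} developed a method of Donaldson and Gournay for making smooth maps holomorphic by inserting many spheres. With that method, Beraldo \cite{Be} identified a stabilization of the space of based holomorphic spheres in a smooth projective rationally connected variety with its double loop space. This is the closest result known to us about the higher homotopy of such mapping spaces. It concerns a constant target and genus $0$, and it keeps track of bubbles, which $\Sect{Y}$ forgets. We do not use these results.

\ssec{The idea of the proof}

\sssec{}
A non-empty space $M$ is contractible if the involution of $M\times M$ that exchanges the factors is homotopic to the identity. We regard a pair of sections of $Y$ as one section over the split double cover of $X$, and we move the cover.

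For suitable $q_1,\dots,q_n\in K$, consider the double covers
$$w^2=(c_0+c_1q_1+\dots+c_nq_n)^2+t\,(c_1^2+\dots+c_n^2),\qquad t\in\BA^1,\quad [c]\in\BP^n.$$
For $t$ large and $c$ real, such a cover consists of two copies of $X$ joined by thin necks. Going around the non-trivial loop in $\BP^n(\mathbb R)$ exchanges the two copies. We carry a pair of sections around this loop, mapping the necks to rational curves in the fibers. This realizes the exchange by a homotopy, in a space where the cover is allowed to vary.

The parameter $t$ is algebraic and $\BP^n$ is proper, so for projective $Y$ the homotopy specializes to $t=0$. There all the covers are canonically split, and we get a homotopy in $M\times M$.

\sssec{}
Several ingredients are borrowed. Killing obstructions by attaching rational curves is the comb technique of Koll\'ar, Miyaoka and Mori \cite{KMM}. Deforming a cover of $X$ and specializing it to a reducible one is the idea of \cite{GHS}. Sprays are due to Gromov \cite{Gr}. Weighting the attached curves by a partition of unity on the parameter space occurs in \cite{HW} and in \cite[Sect.~1.6]{Be}; the latter credits the device to an earlier paper, cited there as [Ber26], which we have not seen.

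\ssec{Conventions}\label{ss:conv}

\sssec{}
Varieties are separated, and compact spaces are metrizable. As in \cite{Ga}, prestacks are defined on affine schemes of finite type over $k$. For a prestack $\CZ$ we set
$$H_\bullet(\CZ)=\underset{S\to\CZ}{\on{colim}}\,H_\bullet(S),\qquad
\CZ^{\on{top}}=\underset{S\to\CZ}{\on{colim}}\,S(\BC).$$
Here $H_\bullet(S)$ is the complex of de Rham chains. The second colimit is defined for $k=\BC$ and is taken in homotopy types; in that case $H_\bullet(\CZ)$ is the homology of $\CZ^{\on{top}}$ with complex coefficients. We say that $\CZ$ is \emph{homologically contractible} if $H_\bullet(\CZ)\to k$ is an isomorphism.

\sssec{}
By a \emph{realization} $h$ we mean either of these two functors. Both commute with colimits and satisfy the K\"unneth formula. Both satisfy descent for Zariski covers and for finite faithfully flat covers; see \cite[Sect.~3]{GR} and \cite[Sect.~3]{Bl}. Colimits of prestacks commute with base change. Hence $h$ inverts a map of prestacks as soon as it inverts all its base changes to affine schemes.

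\section{An indscheme model for the space of rational sections}

\ssec{Rational sections}

\sssec{}\label{sss:sect}
Let $Y$ be a variety over $K$. Spread it out to a separated scheme $\CY$ of finite type over a non-empty open $X^\circ\subset X$. An $S$-point of $\Sect{Y}$ is an $X^\circ$-morphism $\Omega\to\CY$, where $\Omega\subset S\times X^\circ$ is an open subset that surjects onto $S$. Two morphisms are identified if they agree on a smaller subset of this kind. The result does not depend on $\CY$. For constant $Y$ this is the prestack of \cite[Sect.~0.5.1]{Ga} and \cite{Ba}.

\begin{lem}\label{l:Zariski}
Let $Y$ be irreducible, with a finite cover by non-empty open subsets $U_\alpha$. If $h(\Sect{U})\simeq h(\on{pt})$ for every intersection $U$ of one or more of the $U_\alpha$, then $h(\Sect{Y})\simeq h(\on{pt})$.
\end{lem}

\begin{proof}
Given an $S$-point of $\Sect{Y}$, the points of $S$ at which the section lies generically in $U_\alpha$ form an open subset. These subsets cover $S$, and their formation commutes with intersections because $X$ is irreducible. By Zariski descent, $h(\Sect{Y})$ is the colimit of the objects $h(\Sect{U})$ over the poset of non-empty sets of indices. This poset is contractible.
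\end{proof}

\sssec{}
Fix $\infty\in X$. Put $R_d=H^0(X,\CO(d\cdot\infty))$ and $R=\bigcup_dR_d$.

Let $Y\subset\BP^N_K$ be closed and let $U\subset Y$ be open. Let $Q_d(Y)$ be the closed subscheme of $R_d^{N+1}-\{0\}$ formed by the vectors $F$ that satisfy the homogeneous equations of $Y$. Let $Q_d(U)\subset Q_d(Y)$ be the open subscheme on which the point $[F]\in Y(K)$ lies in $U$. We obtain an indscheme and a map
$$Q(U):=\underset{d}{\on{colim}}\,Q_d(U)\to\Sect{U}.$$
This is a variant of Drinfeld's space of quasi-maps. Over $\BC$ we use the same notation for the spaces of complex points. A map from a compact space to $Q(U)$ always means a continuous map to some $Q_d(U)$.

\ssec{Admissible families}

In this subsection $k=\BC$.

\sssec{}
Let $O\subset X$ be open in the classical topology, and let $f_s:O\to\BP^N$ be holomorphic maps indexed by a topological space $S$. We call this family \emph{admissible} if, locally on $S\times O$, one can write
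$$f_s(x)=[B_s(x)]\quad\text{whenever }B_s(x)\neq0,$$
where $B$ is a continuous function of $(s,x)$ with values in $\BC^{N+1}$, and each $B_s$ is holomorphic with isolated zeros. We call $B$ a \emph{presentation}. The degree of $f_s$ may jump in an admissible family.

When $O=X$, a \emph{lift} of the family is a continuous map $F:S\to R_d^{N+1}-\{0\}$, for some $d$, such that $[F_s]=f_s$.

\begin{lem}\label{l:lift}
An admissible family of maps $X\to\BP^N$ indexed by a compact space $S$ has a lift. The lift can be chosen to agree, on a closed subset $A\subset S$, with a lift given on a neighborhood of $A$. In particular, any two lifts are homotopic through lifts.
\end{lem}

\begin{proof}
We first find a lift near a point $s_0$. We may assume that the $0$-th coordinate of $f_{s_0}$ is not identically zero. Cover $X$ by the interiors of finitely many closed discs, each carrying a presentation $B$ whose $0$-th coordinate $B^0_{s_0}$ has no zeros on the boundary. For $s$ near $s_0$, the zeros of $B^0_s$ in such a disc form an effective divisor of constant degree that varies continuously. Let $E_s$ be the sum of these divisors. It bounds the poles of the rational functions $f^i_s/f^0_s$.

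For large $d$, the spaces $H^0(X,\CO(d\cdot\infty-E))\subset R_d$ form a vector bundle of positive rank on the relevant symmetric power of $X$. Choose a non-zero $r_s\in H^0(X,\CO(d\cdot\infty-E_s))$, continuously in $s$ near $s_0$. Then
$$r_s\cdot(1,f_s^1/f_s^0,\dots,f_s^N/f_s^0)$$
lies in $R_d^{N+1}$. It is continuous in $s$, because its values on a small open subset of $X$ are.

Now take a finite open cover of $S$ with lifts $F^{(0)},\dots,F^{(m)}$, all with values in one $R_d^{N+1}$. We arrange that $F^{(0)}$ is the given lift and that the other open sets miss $A$. Let $\chi_\alpha$ be a subordinate partition of unity, and let $r\in R$ have a pole of order $>d$. Set
$$F_s=\sum_\alpha\chi_\alpha(s)\,r^\alpha F^{(\alpha)}_s.$$
The non-zero summands are proportional over $K$ and have distinct orders of pole at $\infty$. So $F_s\neq0$ and $[F_s]=f_s$. The last assertion follows by applying this to $S\times[0,1]$.
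\end{proof}

\ssec{Comparison of the two spaces}

\begin{prop}\label{p:model}
Both realizations invert the map $Q(U)\to\Sect{U}$.
\end{prop}

\begin{proof}
Let $S$ be an affine scheme mapping to $\Sect{U}$, and let $Q_S$ be the fiber product. Clearing denominators, we see that Zariski locally on $S$ the given point comes from a vector $F'\in(\CO(S)\otimes R)^{N+1}$ that is non-zero on every fiber. There $Q_S$ is the closed sub-indscheme of $S\times(R^{N+1}-\{0\})$ defined by $F\wedge F'=0$.

Suppose that $k=\BC$. Then $S(\BC)$ indexes an admissible family, and the continuous sections of $Q_S(\BC)\to S(\BC)$ are its lifts. Consider a map from a ball to $S(\BC)$ together with a lift over the boundary. After a reparametrization, the map is radially constant on a collar, and Lemma~\ref{l:lift} extends the lift over the ball. So $Q_S^{\on{top}}\to S^{\on{top}}$ is an equivalence.

For general $k$, the data are defined over a countable algebraically closed subfield, which embeds into $\BC$. De Rham homology of schemes, and hence of indschemes, commutes with extension of the ground field. So $H_\bullet(Q_S)\simeq H_\bullet(S)$.
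\end{proof}

\section{Deforming a compact family of sections}\label{s:gluing}

In this section $k=\BC$, and $Y\subset\BP^N_K$ is smooth, projective and rationally connected, of positive dimension. Choose $X^\circ\subset X-\{\infty\}$ so that the closure $\CY\subset X^\circ\times\BP^N$ of $Y$ is smooth over $X^\circ$, with rationally connected fibers \cite[IV.3.11]{Ko}.

\ssec{Sprays}

\sssec{}
The $K$-derivations of the homogeneous coordinate ring of $Y$ form a finitely generated graded module. They span the tangent spaces of the affine cone over $Y$ away from its vertex. Multiply homogeneous generators by all monomials of suitable degrees, and clear denominators. We obtain vector fields $\eta_1,\dots,\eta_m$ on $\BA^{N+1}_K$ whose components are homogeneous of one degree $a+1\geq1$, with coefficients in some $R_{a'}$. After shrinking $X^\circ$, they are tangent to the cone over $\CY_x$ for every $x\in X^\circ$, and span its tangent space at every non-zero point.

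\sssec{}
Fix $d$, and put
$$L=\CO(d\cdot\infty),\qquad V=\CO(-(ad+a')\cdot\infty)^{\oplus m}.$$
We view $F\in Q_d(Y)$ as a section of $L^{\oplus(N+1)}$. For every $x\in X$ and $\xi\in V_x$, the expression $\sum_\mu\xi_\mu\eta_\mu$ is a well-defined polynomial vector field on $L_x^{\oplus(N+1)}$. Let $\widehat\Phi(F,\xi)$ be the image of $F(x)$ under its flow at time $1$.

For $F$ in a bounded set, $\widehat\Phi$ is defined and holomorphic for $\xi$ in a neighborhood of the zero section of $V$. It vanishes exactly when $F(x)=0$.

We say that $x$ is \emph{regular} for $F$ if $x\in X^\circ$ and $F(x)\neq0$. All but at most $d$ points of $X^\circ$ are regular. For such $x$, the map $\xi\mapsto[\widehat\Phi(F,\xi)]$ takes values in $\CY_x$ and is a submersion at $0\in V_x$.

For the rest of the section we fix a compact space $S$ and a continuous map $s\mapsto F_s$ from $S$ to $Q_d(Y)$. We write $\Phi_s(\xi)=[\widehat\Phi(F_s,\xi)]$.

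\sssec{}\label{sss:sigma}
Let $x_0$ be regular for $F_{s_0}$, and put $y_0=[F_{s_0}(x_0)]$. Trivialize $V$ near $x_0$, and choose a subspace $E\subset V_{x_0}$ that maps isomorphically onto $T_{y_0}\CY_{x_0}$.

Let $(s,\xi,y)$ be close to $(s_0,0_{x_0},y_0)$, with $\xi\in V$ and $y\in\CY$ over the same point of $X$. By the inverse function theorem there is a unique small $e\in E$ with $\Phi_s(\xi+e)=y$. Put $\sigma_s(\xi,y)=\xi+e$. This map is continuous, is holomorphic in $(\xi,y)$, and satisfies
\begin{equation}\label{e:sigma}
\Phi_s(\sigma_s(\xi,y))=y,\qquad \sigma_s(\xi,\Phi_s(\xi))=\xi.
\end{equation}

\ssec{Rational curves in the fibers}

\begin{lem}\label{l:curves}
{\rm(a)} Let $y_0\in\CY_x$. For every $\nu$ in some non-empty open subset of $T_{y_0}\CY_x$, there are a neighborhood $O\subset\CY$ of $y_0$ and a holomorphic map $G:O\times\BP^1\to\CY$ over $X^\circ$ such that
$$G(y,0)=y,\qquad \partial_wG(y_0,0)=\nu.$$

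\noindent{\rm(b)} Every point of $\CY\times_{X^\circ}\CY$ has a neighborhood $O$ with a holomorphic map $G:O\times\BP^1\to\CY$ over $X^\circ$ such that
$$G((y_1,y_2),1)=y_1,\qquad G((y_1,y_2),-1)=y_2.$$

\noindent In both cases one can arrange that $G=[\widehat G]$ on $O\times\BC$, where $\widehat G$ is a nowhere vanishing $\BC^{N+1}$-valued polynomial in $w$ whose coefficients are holomorphic on $O$.
\end{lem}

\begin{proof}
Any one or two points of $\CY_x$ lie on a curve $g:\BP^1\to\CY_x$ with $g^*T\CY_x$ ample \cite[IV.3.9]{Ko}. We parametrize it so that the points are $g(0)$ in (a), and $g(1)$, $g(-1)$ in (b). If the two points in (b) coincide, we precompose with $w\mapsto w^2$.

We have $H^1(\BP^1,g^*T\CY_x(-2))=0$. Hence, for any subscheme $\Sigma\subset\BP^1$ of length $2$, the restriction map of relative Hom schemes
$$\on{Hom}_{X^\circ}(\BP^1\times X^\circ,\CY)\to\on{Hom}_{X^\circ}(\Sigma\times X^\circ,\CY)$$
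is smooth at $g$ \cite[II.1.7, II.3.5]{Ko}. For $\Sigma=\{1,-1\}$, a local section of this map gives (b). For $\Sigma=2\cdot\{0\}$, we see that the curves near $g$ sending $0$ to $y_0$ realize an open set of tangent vectors. A local section of evaluation at $0$ through such a curve gives (a). Finally, maps $\BP^1\to\BP^N$ of a fixed degree form an open subset of the projectivization of a space of polynomials, which gives $\widehat G$ locally.
\end{proof}

\sssec{}\label{sss:tooth}
Let $x_0$ be regular for $F_{s_0}$. Choose $\sigma$ as in Sect.~\ref{sss:sigma} and $G$ as in Lemma~\ref{l:curves}(a). For $(s,\xi,w)$ near $(s_0,0_{x_0},0)$, set
$$\tau_s(\xi,w)=\sigma_s\bigl(\xi,G(\Phi_s(\xi),w)\bigr).$$
We call $\tau$ a \emph{tooth}. By \eqref{e:sigma}, $\tau_s(\xi,0)=\xi$. The \emph{direction} of the tooth is the local holomorphic section $\dot\tau_s(x)=\partial_w\tau_s(0_x,0)$ of $V$.

The vector $\dot\tau_{s_0}(x_0)$ is the lift of $\nu$ to $E$. Since both $\nu$ and $E$ can be varied, the directions of teeth at $(s_0,x_0)$ fill a set with non-empty interior in $V_{x_0}$. In particular, they span $V_{x_0}$.

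\ssec{The gluing statement}

\sssec{}
A \emph{disc} will mean a closed coordinate disc $\{|\zeta|\leq2\}$ in $X^\circ$. Its \emph{core} is $\{|\zeta|<1\}$, and its \emph{rim} is $\{1\leq|\zeta|\leq2\}$. For a compact $Z\subset X$, let $\CO(Z,V)$ be the Banach space of continuous sections of $V$ on $Z$ that are holomorphic in the interior.

Suppose that we are given the following data, where $n,l\geq0$:
\begin{itemize}
\item disjoint discs $D_1,\dots,D_n$, with rims $A_i$;
\item distinct points $p_1,\dots,p_l\in X^\circ$ outside these discs;
\item for each $i$, a \emph{jump} $\gamma_{i,s,\eps}$. By this we mean a fiber-preserving holomorphic map to $V$, defined on a fixed neighborhood in $V$ of the zero section over $A_i$, which depends continuously on $(s,\eps)\in S\times[0,\eps_0]$ and is the identity for $\eps=0$.
\end{itemize}
Let $X'\subset X$ be the complement of the closures of the cores.

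\begin{prop}\label{p:glue}
For all $s\in S$, and all sufficiently small $\eps\geq0$ and $b\in V_{p_1}\oplus\dots\oplus V_{p_l}$, there are sections $v_i\in\CO(D_i,V)$ and a holomorphic map $u:X'\to\BP^N$, which is a section of $\CY$ over $X'\cap X^\circ$, with the following properties.

\noindent{\rm(i)} The $v_i$ depend continuously on $(s,\eps,b)$, and the maps $u$ form an admissible family.

\noindent{\rm(ii)} At points regular for $F_s$, we have $u=\Phi_s\circ\gamma_{i,s,\eps}\circ v_i$ on $A_i\cap X'$, and $u(p_\mu)=\Phi_s(b_\mu)$.

\noindent{\rm(iii)} If $b=0$ and all the $\gamma_{i,s,\eps}$ are the identity, then $v_i=0$ and $u=[F_s]$.
\end{prop}

By (i) and (iii), the $v_i$ tend to $0$ with $(\eps,b)$, uniformly in $s$.

\ssec{Proof of Proposition~\ref{p:glue}}

\sssec{Step 1: choice of teeth}
Put $p=\sum_\mu p_\mu$. The finite-dimensional space
$$\Xi=H^0(X,V^\vee\otimes\Omega^1_X(p))$$
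is Serre dual to $H^1(X,V(-p))$. A tooth $\tau$ and a point $x\notin p$ of its domain define, up to a scalar, a functional $\omega\mapsto\langle\omega(x),\dot\tau_s(x)\rangle$ on $\Xi$.

Fix $s_0$. A non-zero $\omega\in\Xi$ is non-zero at some point that is regular for $F_{s_0}$ and lies outside $p$ and the discs. By Sect.~\ref{sss:tooth}, finitely many teeth at such points give functionals that span $\Xi^\vee$. They continue to do so for $s$ in a compact neighborhood of $s_0$.

Cover $S$ by finitely many of these neighborhoods. We obtain teeth $\tau_j$ at points $x_j$, indexed by a finite set $J$, which we may take to be non-empty. Spanning is an open condition, so after moving the $x_j$ slightly we may assume that they are distinct. Choose small discs $D_j$ centered at the $x_j$, with coordinates $\zeta_j$ and rims $A_j$, disjoint from each other, from the $D_i$ and from $p$.

Choose continuous functions $\chi_j\geq0$ on $S$ such that $\chi_j$ has compact support in the open set of parameters for which $\tau_j$ is defined, and is positive on the compact neighborhood for which $\tau_j$ was chosen. Then for every $s\in S$ the functionals
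\begin{equation}\label{e:functionals}
\omega\mapsto\chi_j(s)\,\langle\omega(x_j),\dot\tau_{j,s}(x_j)\rangle,\qquad j\in J,
\end{equation}
span $\Xi^\vee$.

\sssec{Step 2: the equations}
Let $X''$ be the complement of the cores of all the discs $D_i$ and $D_j$. The unknowns are
$$v\in\CO(X'',V),\quad v_i\in\CO(D_i,V),\quad v_j\in\CO(D_j,V),\quad\lambda\in\BC^J,$$
and the equations are
\begin{equation}\label{e:system}
\begin{aligned}
v-\gamma_{i,s,\eps}(v_i)&=0&&\text{in }\CO(A_i,V),\\
v-\tau_{j,s}\bigl(v_j,\chi_j(s)\lambda_j/\zeta_j\bigr)&=0&&\text{in }\CO(A_j,V),\\
v(p_\mu)-b_\mu&=0&&\text{in }V_{p_\mu}.
\end{aligned}
\end{equation}
When $\chi_j(s)=0$ the second equation reads $v-v_j=0$, and we use this as its meaning where $\tau_{j,s}$ is undefined. The left-hand sides form a holomorphic map $\CE_{s,\eps,b}$ from a ball in a Banach space to a Banach space. It depends continuously on $(s,\eps,b)$ in the supremum norm, and $\CE_{s,0,0}(0)=0$.

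We claim that the derivative of $\CE_{s,0,0}$ at $0$ is surjective. On the subspace $\lambda=0$ it is the map
$$(v,v_i,v_j)\mapsto(v-v_i,\ v-v_j,\ v(p_\mu)).$$
Evaluation at $p$ is surjective on $\CO(X'',V)$, because $X''$ lies in an affine curve. So the cokernel of this map is that of the \v{C}ech differential of $V(-p)$, which is $H^1(X,V(-p))$. Continuity up to the boundary does not affect this: in a splitting of a cocycle on the interiors, each term equals, near its boundary, the other term plus or minus the cocycle.

The derivative in $\lambda_j$ is the cocycle $-\chi_j(s)\dot\tau_{j,s}/\zeta_j$ on $A_j$. By the residue formula for the Serre pairing, its class is a non-zero multiple of the functional \eqref{e:functionals}. These classes span the cokernel, which proves the claim.

\sssec{Step 3: the solution}
The derivative has a bounded right inverse, since it is surjective with finite-dimensional kernel. Using Neumann series and a partition of unity on $S$, we choose right inverses $\varrho_s$ that depend continuously on $s$. By the Cauchy estimates, the map
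$$z\mapsto z-\CE_{s,\eps,b}(\varrho_sz)$$
is a uniform contraction of a fixed small ball, for all $s$ and all small $(\eps,b)$. Its fixed point gives a solution of \eqref{e:system} that is continuous in $(s,\eps,b)$. This solution is zero whenever $\CE_{s,\eps,b}(0)=0$.

On $X''$ put $u=[\widehat\Phi(F_s,v)]$. On $D_j$ put
$$u=G_j\bigl(\Phi_s(v_j),\chi_j(s)\lambda_j/\zeta_j\bigr)$$
if $\tau_{j,s}$ is defined, and $u=[\widehat\Phi(F_s,v_j)]$ if $s$ is outside the support of $\chi_j$. These definitions agree on overlaps, by \eqref{e:sigma} and \eqref{e:system}. The expressions involving $\widehat\Phi$ are presentations. The displayed expression has the presentation
$$\zeta_j^{\,e}\cdot\widehat G_j\bigl(\Phi_s(v_j),\chi_j(s)\lambda_j/\zeta_j\bigr),$$
where $e$ is the degree of $\widehat G_j$. So the family is admissible, and (i)--(iii) hold. \qed

\section{Proof of the main theorem}

\ssec{The two main steps}

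Let $k=\BC$, and let $Y\subset\BP^N_K$ be as in Sect.~\ref{s:gluing}. The first step treats $Y$ itself, and the second passes to its open subsets.

\begin{prop}\label{p:proper}
Any two maps from a compact space to $Q(Y)$ are homotopic.
\end{prop}

\begin{prop}\label{p:open}
Let $U\subset Y$ be a non-empty open subset. Let $S$ be compact, let $A\subset S$ be closed, and let $F:S\to Q(Y)$ send $A$ to $Q(U)$. Then $F$ is homotopic to a map into $Q(U)$, by a homotopy that keeps $A$ in $Q(U)$.
\end{prop}

\ssec{Deduction of Theorem~\ref{t:main}}

The case of dimension $0$ is trivial. By Lemma~\ref{l:Zariski}, it is enough to treat a smooth rationally connected \emph{affine} variety $U$ over $K$. By resolution of singularities, $U$ is open in a smooth projective $Y$. Rational connectedness is a birational invariant of smooth projective varieties, so $Y$ is rationally connected. By Proposition~\ref{p:model}, we may replace $\Sect{U}$ by $Q(U)$.

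Let $k=\BC$. The space $Q(Y)$ is non-empty by \cite{GHS}, so $Q(U)$ is non-empty by Proposition~\ref{p:open}. A map from a sphere to $Q(U)$ extends to a map from the ball to $Q(Y)$, by Proposition~\ref{p:proper}. By Proposition~\ref{p:open}, it is then null-homotopic in $Q(U)$. This proves (b), and also (a) for $k=\BC$.

For general $k$, the data $X$, $\infty$ and $U\subset Y\subset\BP^N_K$ are defined over a countable algebraically closed subfield $k_0$. Choose an embedding $k_0\subset\BC$. Rational connectedness is invariant under extensions of algebraically closed fields, and $H_\bullet(Q(U))=\on{colim}_dH_\bullet(Q_d(U))$ commutes with them. So (a) follows from the complex case. \qed

\medskip

Corollary~\ref{c:main} follows from the theorem and Proposition~\ref{p:Ran} of the appendix.

\ssec{Proof of Proposition~\ref{p:open}}

Suppose that $F$ takes values in $Q_d(Y)$, and let $O\subset Q_d(Y)$ be a relatively compact open neighborhood of its image. Let $\CZ\subset\CY$ be the closure of $Y-U$. Choose
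$$l>d+\dim Q_d(Y)$$
distinct points $p_\mu\in X^\circ$ with $\CZ_{p_\mu}\neq\CY_{p_\mu}$. Let $\mathbb B\subset\bigoplus_\mu V_{p_\mu}$ be a product of small balls around $0$.

Consider the set of pairs $(F',b)\in O\times\mathbb B$ such that, for every $\mu$, the vector $\widehat\Phi(F',b_\mu)$ is zero or lies in the cone over $\CZ_{p_\mu}$. This set is analytic. For fixed $F'$, each $p_\mu$ that is regular for $F'$ imposes a non-trivial condition on $b_\mu$, and there are at least $l-d$ such points. So the set has dimension less than $\dim\mathbb B$, and its projection to $\mathbb B$ has measure zero.

Apply Proposition~\ref{p:glue} with $n=0$. We obtain an admissible family $u_{s,b}\in Y(K)$ with $u_{s,0}=[F_s]$. If $b$ lies outside the above set of measure zero, then for each $s$ some value $u_{s,b}(p_\mu)$ is not in $\CZ$. Thus $u_{s,b}\in U(K)$ for all $s$.

Membership in $U(K)$ is an open condition in an admissible family. So, if we also take $b$ small enough, then $u_{s,\lambda b}\in U(K)$ for all $s\in A$ and $\lambda\in[0,1]$. By Lemma~\ref{l:lift}, the family $u_{s,\lambda b}$ lifts to the required homotopy. \qed

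\ssec{A family of double covers}

We now prepare the proof of Proposition~\ref{p:proper}.

\sssec{}
Let $\Mat$ be the space of square matrices of size $N+1$. We embed $W=Y\times_KY$ in $\BP(\Mat)_K$ by the Segre map. Transposition preserves $W$ and exchanges its factors. For a matrix $P$ we write $P^+$ and $P^-$ for its symmetric and antisymmetric parts.

\sssec{}\label{sss:P}
Let $x_1,\dots,x_n\in X$ be distinct points, and let $q_i\in K$ have a pole at $x_i$ and no other pole. For $t\in\BC$ and $c\in\BC^{n+1}-\{0\}$ put
$$q_c=c_0+\sum_{i=1}^nc_iq_i,\qquad \Delta_{t,c}=q_c^2+t\sum_{i=1}^nc_i^2.$$
Both are non-zero elements of $K$. For $e\geq0$, let
$$\CP_e\subset\BA^1\times\BP^n\times\BP(\Mat\otimes R_e)$$
be the set of triples $(t,[c],[P])$ for which the matrix
$$q_cP^++wP^-$$
satisfies the homogeneous equations of $W$ in the ring $K[w]/(w^2-\Delta_{t,c})$.

The condition is unchanged when $c$ is rescaled, as one sees by rescaling $w$. It amounts to the vanishing of finitely many polynomials in $(t,c,P)$ with coefficients in $K$. So $\CP_e$ is Zariski closed, and hence projective over $\BA^1$.

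Put $o=[1:0:\dots:0]$. If $t=0$ or $[c]=o$, then $\Delta_{t,c}=q_c^2$, and the condition says exactly that $[P]\in W(K)$. Writing $\overline Q_e(W)=Q_e(W)/\BC^\times$, we therefore have
\begin{equation}\label{e:split}
(\CP_e)_{t=0}=\BP^n\times\overline Q_e(W),\qquad \BA^1\times\{o\}\times\overline Q_e(W)\subset\CP_e.
\end{equation}

\sssec{}
The next lemma lets us pass from large $t$ to $t=0$.

\begin{lem}\label{l:specialize}
Let $\CP\to\BA^1$ be a projective morphism of complex schemes, and let $S$ be compact. Let $\alpha_t,\beta_t:S\to\CP_t(\BC)$ be maps that are jointly continuous in $s\in S$ and $t\in\BC$. If $\alpha_t$ and $\beta_t$ are homotopic for infinitely many $t$, then $\alpha_0$ and $\beta_0$ are homotopic.
\end{lem}

\begin{proof}
Over the complement $T$ of a finite subset of $\BC$, the map $\CP(\BC)\to\BC$ is a topological fiber bundle \cite[Corollaire 5.1]{Ve}. Hence the set of $t\in T$ for which $\alpha_t\simeq\beta_t$ is open and closed in $T$. It is non-empty, so it is all of $T$.

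Complex varieties are triangulable, so there is a retraction $r$ of a neighborhood of $\CP_0(\BC)$ in $\CP(\BC)$ onto $\CP_0(\BC)$. By properness, this neighborhood contains all the fibers over a small disc around $0$. For $t\in T$ in that disc,
$$\alpha_0\simeq r\circ\alpha_t\simeq r\circ\beta_t\simeq\beta_0.\qedhere$$
\end{proof}

\ssec{Proof of Proposition~\ref{p:proper}}

Let $S$ be compact, and let $F,F':S\to Q_d(Y)$ be two maps. Put
$$M_s=F_s\otimes F'_s\in Q_{2d}(W),$$
and let $M_s^\top$ be its transpose. The variety $W$ is smooth, projective and rationally connected, so Sect.~\ref{s:gluing} applies to it. From now on $V$, $\Phi_s$ and $\sigma_s$ refer to $W$ and the family $M_s$, and $X^\circ$ is chosen to suit both $Y$ and $W$.

\sssec{Step 1: choice of necks}
For each $s_0\in S$, choose a point $x_0$ regular for $M_{s_0}$. Choose $\sigma$ as in Sect.~\ref{sss:sigma}, and $G$ as in Lemma~\ref{l:curves}(b) near the point $[M_{s_0}(x_0)]$. These choices remain valid for all $(s,x)$ near $(s_0,x_0)$.

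By compactness, we obtain an open cover $S_1,\dots,S_n$ of $S$, and maps $\sigma_i$ and $G_i$ valid for $s\in S_i$ and $x$ in some non-empty open subset of $X^\circ$. Inside these open subsets choose pairwise disjoint discs $D_i$, with centers $x_i$, coordinates $\zeta_i$ and rims $A_i$. Choose $q_i$ as in Sect.~\ref{sss:P}. Choose real continuous functions $\chi_i$ on $S$, with compact support in $S_i$, such that $\sum_i\chi_i^2=1$.

\sssec{Step 2: the loops}
For $s\in S$, $\theta\in[0,\pi]$ and $\eps>0$, set
\begin{equation}\label{e:loop}
t=\eps^{-2},\qquad c=\bigl(\cos\theta,\ \eps\chi_1(s)\sin\theta,\ \dots,\ \eps\chi_n(s)\sin\theta\bigr).
\end{equation}
As $\theta$ runs from $0$ to $\pi$, the point $[c]$ describes a loop based at $o$, while $q_c$ goes from $1$ to $-1$. With $\psi=\sum_i\chi_i(s)q_i$, we have
$$\Delta:=\Delta_{t,c}=1+2\eps\psi\sin\theta\cos\theta+\eps^2\psi^2\sin^2\theta.$$
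The right-hand side makes sense also for $\eps=0$. Let $\Delta_i$ be the same expression with the $i$-th term of $\psi$ omitted.

As $\eps\to0$, the function $\Delta$ tends to $1$ uniformly away from any neighborhood of the points $x_i$, and $\Delta_i$ tends to $1$ uniformly near $D_i$. On these sets we use the square roots that are close to $1$. Near $A_i$ put
$$w_i=\sqrt{\Delta}/\sqrt{\Delta_i}.$$
This function is identically $1$ if $\eps=0$, if $\theta\in\{0,\pi\}$, or if $\chi_i(s)=0$.

\sssec{Step 3: gluing}
For $y$ in the domain of $G_i$, put
$$\Gamma_i(y,w)=\bigl(G_i(y,w),\,G_i(y,-w)\bigr).$$
Then $\Gamma_i(y,1)=y$. For $s\in S_i$ define
$$\gamma_i(\xi)=\sigma_{i,s}\bigl(\xi,\Gamma_i(\Phi_s(\xi),w_i)\bigr).$$
By \eqref{e:sigma}, this is the identity whenever $w_i\equiv1$. Extending it by the identity for $s\notin S_i$, we obtain a jump along $A_i$, with parameter space $S\times[0,\pi]$.

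Apply Proposition~\ref{p:glue} with $l=0$. For $\eps$ in some interval $[0,\eps_1]$, we obtain an admissible family of maps $u:X'\to\BP(\Mat)$, and maps $u_i=\Phi_s(v_i)$ on $D_i$. They have the following properties:
\begin{itemize}
\item if $s\in S_i$, then $u_i$ takes values in the domain of $G_i$, and $u=\Gamma_i(u_i,w_i)$ on $A_i\cap X'$;
\item if $\chi_i(s)=0$, then $u=u_i$ on $A_i\cap X'$;
\item if $\theta\in\{0,\pi\}$, then $u=[M_s]$.
\end{itemize}
The two components of $u$ are the values of a section on the two sheets of the cover $w^2=\Delta$, and $G_i$ joins them across the $i$-th neck. The next step turns this into a point of $\CP_e$.

\sssec{Step 4: an admissible family on all of $X$}
From now on $\eps\in[\eps_1/2,\eps_1]$, so that $q_c\neq0$. If $B$ is a local presentation of $u$, put
\begin{equation}\label{e:rho}
\rho=\bigl[\sqrt\Delta\,B^++q_cB^-\bigr].
\end{equation}
This defines an admissible family of maps $\rho:X'\to\BP(\Mat)$, indexed by $(s,\theta,\eps)$. We claim that it extends to an admissible family on $X$.

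If $s$ is outside the support of $\chi_i$, then $u$ extends over $D_i$ as $u_i$, and $q_c$ and $\sqrt\Delta=\sqrt{\Delta_i}$ are holomorphic on $D_i$. So \eqref{e:rho} itself gives the extension.

Now let $s\in S_i$. Transposing the matrix $\widehat G_i(u_i,w)\otimes\widehat G_i(u_i,-w)$ has the effect of replacing $w$ by $-w$. Hence
$$\widehat G_i(u_i,w)\otimes\widehat G_i(u_i,-w)=B_i^+(w^2)+wB_i^-(w^2),$$
where $B_i^+$ and $B_i^-$ are polynomials whose coefficients are, respectively, symmetric and antisymmetric matrices. These coefficients are holomorphic in the interior of $D_i$ and continuous in the parameters. Setting $w=w_i$ gives a presentation of $u$ on the rim. We substitute it in \eqref{e:rho} and divide by $w_i$, to find
$$\rho=\bigl[\sqrt{\Delta_i}\;B_i^+(\Delta/\Delta_i)+q_c\,B_i^-(\Delta/\Delta_i)\bigr].$$
The root $\sqrt\Delta$ no longer appears. The expression in brackets is meromorphic in the interior of $D_i$ and is not identically zero. Its only possible pole is at $x_i$, and has bounded order. Multiplying by a fixed power of $\zeta_i$, we obtain a presentation. This proves the claim.

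\sssec{Step 5: the homotopy for large $t$}
By Lemma~\ref{l:lift}, the family $\rho$ has a lift $P=P(s,\theta,\eps)$ with values in $\Mat\otimes R_e$, for a single $e$. We claim that, with $(t,c)$ as in \eqref{e:loop}, the triple $(t,[c],[P])$ lies in $\CP_e$.

Indeed, by \eqref{e:rho}, on $X'$ the matrix $q_cP^++\sqrt\Delta\,P^-$ is proportional to $B$. So it satisfies the equations of $W$, and so does its transpose $q_cP^+-\sqrt\Delta\,P^-$. An element of $K[w]/(w^2-\Delta)$ that vanishes on an open subset of $X$ for both values of $w$ is zero. This proves the claim.

For $\theta=0$ we have $\sqrt\Delta=1$ and $q_c=1$, so $\rho=[M_s]$. For $\theta=\pi$ we have $\sqrt\Delta=1$ and $q_c=-1$, so $\rho=[M_s^\top]$. After increasing $e$, Lemma~\ref{l:lift} joins $P(s,0,\eps)$ to $M_s$, and $P(s,\pi,\eps)$ to $M_s^\top$, through lifts. By \eqref{e:split}, these homotopies take place in $\CP_e$, over the point $o$. We conclude that the maps
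$$\alpha_t(s)=(t,o,[M_s]),\qquad\beta_t(s)=(t,o,[M_s^\top])$$
are homotopic in the fiber $(\CP_e)_t$ for every $t\in[\eps_1^{-2},4\eps_1^{-2}]$.

\sssec{Step 6: specialization}
By \eqref{e:split}, the maps $\alpha_t$ and $\beta_t$ are defined for all $t\in\BC$. By Lemma~\ref{l:specialize}, they are homotopic for $t=0$. Projecting from $\BP^n\times\overline Q_e(W)$ to the second factor, we obtain an admissible family of points of $W(K)$, indexed by $S\times[0,1]$, that goes from $([F_s],[F'_s])$ to $([F'_s],[F_s])$.

Its first component is again admissible: locally, it is presented by any column of the matrix that is not identically zero. This component goes from $[F_s]$ to $[F'_s]$. By Lemma~\ref{l:lift}, the maps $F$ and $F'$ are homotopic in $Q(Y)$. \qed

\section{Necessity of rational connectedness}

In this section we prove Theorem~\ref{t:converse}. For a quasi-projective $\BC$-variety $U$ we write $Q(U)$ for $Q(U_K)$. Homology is taken with coefficients in $\BQ$.

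\ssec{Maps close to a very general fiber}

\sssec{}
In case (a), let $U\subset Y$ be any non-empty affine open subset, and let $\overline Y$ be a smooth projective compactification of $U$. In case (b), let $U=\overline Y=Y$.

The maximal rationally connected fibration of $\overline Y$ is a proper surjective morphism $\pi:Y^0\to Z$, defined on a dense open subset $Y^0\subset\overline Y$. For very general $z\in Z$, every rational curve in $\overline Y$ that meets the fiber $Y_z$ is contained in it \cite[IV.5.2, IV.5.4]{Ko}. We may assume that $Z$ and $\pi$ are smooth. By hypothesis, $r=\dim Z>0$. Fix such a point $z$ with $Y_z\cap U\neq\emptyset$, and put $U'=U-Y_z$.

\begin{lem}\label{l:rigid}
The closed subset $Q_d(U)-Q_d(U')$ has an open neighborhood $O_d\subset Q_d(U)$ such that, for every $F\in O_d$, the map $[F]$ sends $X$ into a single fiber of $\pi$.
\end{lem}

\begin{proof}
Let $F_n\to F$, where $[F](X)\subset Y_z$. The graphs of the maps $[F_n]$ have bounded degree, so a subsequence converges to a stable map to $X\times\overline Y$. This stable map has the genus of $X$ and has degree $1$ over $X$. It therefore consists of the graph of $[F]$ with trees of rational curves attached. By the choice of $z$, its image in $\overline Y$ lies in $Y_z$. Along the subsequence, $[F_n](X)$ thus eventually lies over a coordinate ball around $z$, and then $\pi\circ[F_n]$ is constant.
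\end{proof}

\ssec{Proof of Theorem~\ref{t:converse}}

The lemma gives a continuous map $O_d\to Z$ whose fiber over $z$ is $Q_d(U)-Q_d(U')$. By excision we obtain homomorphisms that are compatible as $d$ grows, and hence a homomorphism
$$\deg:H_{2r}(Q(U),Q(U'))\to H_{2r}(Z,Z-\{z\})=\BQ.$$

Take a small $r$-dimensional complex ball in $U$ that meets $Y_z$ transversally at its center, and view it as a family of constant maps. It lifts to $Q(U)$ and gives a class of degree $1$. So $Q(U)$ and $Q(U')$ cannot both have the homology of a point. By Proposition~\ref{p:model} and Lemma~\ref{l:Zariski}, this proves (a).

In case (b), let $\Lambda\subset Y$ be a smooth linear section of dimension $r$ that is transversal to $Y_z$. By Lemma~\ref{l:lift}, the family of constant maps indexed by $\Lambda$ lifts to a map $\Lambda\to Q(Y)$. The image of the fundamental class has degree $\#(\Lambda\cap Y_z)>0$, so it is non-zero in $H_{2r}(Q(Y))$. \qed

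\section{An application to D-modules on $\Bun_G$}

\ssec{Generic sections of associated bundles}

\sssec{}
Let $G$ be a connected reductive group acting on a $k$-variety $Y$. Let $\Bun_G^{Y}$ be the prestack whose $S$-points are $G$-bundles $\CP$ on $S\times X$ together with a $G$-equivariant map $\CP|_\Omega\to Y$, given up to shrinking $\Omega$ as in Sect.~\ref{sss:sect}.

\begin{cor}
If $Y$ is smooth and rationally connected, the pullback functor $\fD(\Bun_G)\to\fD(\Bun_G^Y)$ is fully faithful.
\end{cor}

\begin{proof}
We follow \cite[Sect.~4.1]{Ga}. It is enough to prove the assertion after base change to an affine scheme $S\to\Bun_G$, and \'etale locally on $S$. By \cite{DS}, we may then assume that the bundle is trivial over some $\Omega$. The base change is then $S\times\Maps{Y}$.

For $\CF_1,\CF_2\in\fD(S)$, the complex of maps between their pullbacks is
$$\lim_{T\to\Maps{Y}}\on{Hom}\bigl(\CF_1\otimes H_\bullet(T),\CF_2\bigr)
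\simeq\on{Hom}\bigl(\CF_1\otimes H_\bullet(\Maps{Y}),\CF_2\bigr).$$
By Corollary~\ref{c:main}, this is $\on{Hom}(\CF_1,\CF_2)$.
\end{proof}

\sssec{}
For every closed subgroup $H\subset G$, connected or not, the variety $G/H$ is unirational. So the corollary applies to the prestack of $G$-bundles with a generic reduction to $H$.

\section{Appendix: the Ran version}

\ssec{Forgetting the finite set}

For homology, the following comparison is contained in \cite{Ga} and \cite{Ba}. We give an argument that also covers homotopy types.

\begin{prop}\label{p:Ran}
For an affine $k$-variety $Y$, both realizations invert the map $\Maps{Y}_{\Ran X}\to\Maps{Y}$.
\end{prop}

\sssec{}
We use the theorem of Beilinson and Drinfeld that $h(\Ran X)\simeq h(\on{pt})$; see \cite[3.4.1, 4.3.3]{BD} and \cite[Sect.~6]{Ga}.

For homotopy types their argument runs as follows. The space $(\Ran X)^{\on{top}}$ is the connected simplicial set of non-empty finite subsets of the singular complex of $X(\BC)$. Let $\upsilon$ be the idempotent endomorphism of its homotopy groups induced by union with the base point. Every class satisfies $\alpha=\alpha\cup\alpha=\upsilon(\alpha)^2$. Applying $\upsilon$ gives $\upsilon(\alpha)=1$, and so $\alpha=1$.

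\sssec{Proof of Proposition~\ref{p:Ran}}
Let $S$ be an affine scheme mapping to $\Maps{Y}$, and let $\CZ$ be the fiber product. By the description of points in \cite[Sect.~1.7]{Ga}, $\CZ$ is a subfunctor of $S\times\Ran X$. It consists of the finite sets $\bar x$ such that the given rational map is regular outside the graphs of $\bar x$. It is stable under enlarging $\bar x$. We must show that $h(\CZ)\to h(S)$ is an isomorphism.

Zariski locally on $S$, the rational map is regular outside a relative effective Cartier divisor. After a finite faithfully flat base change, this divisor is a sum of graphs. By descent, we may therefore assume that $\CZ\to S$ has a section $\bar x_0$.

The projection $\Ran X\times\CZ\to\CZ$ is inverted by $h$. Hence its two sections, given by $\bar x$ and by $\bar x_0$, become homotopic. Composing them with the union map, we see that the identity of $h(\CZ)$ is homotopic to the map induced by $\bar x\mapsto\bar x\cup\bar x_0$. The latter factors as
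$$\CZ\to S\times\Ran X\to\CZ.$$
So the map $h(\CZ)\to h(S\times\Ran X)\simeq h(S)$ has a left inverse. The section $\bar x_0$ gives it a right inverse. \qed

\end{document}
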